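\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem*{thrm}{Theorem}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theo]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[theo]{Remark}
\newtheorem{exa}[theo]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ek}{\mathcal{E}_K}
\newcommand{\ekd}{\mathcal{E}_K^\dagger}
\newcommand{\rig}{\mathrm{rig}}
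\newcommand{\Isoc}{\mathrm{Isoc}^\dagger}
\newcommand{\DR}{\mathrm{DR}}
\newcommand{\RG}{\mathbf{R}\Gamma}
\newcommand{\Rlim}{\mathbf{R}\mathrm{lim}}
\newcommand{\weak}[1]{\langle #1\rangle^\dagger}
\newcommand{\tate}[1]{\langle #1\rangle}
\newcommand{\lser}[1]{(\!(#1)\!)}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\colim}{colim}

\title{Rigid cohomology over valued fields:\\ finite dimensionality and base change}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lazda and P\'al refined the rigid cohomology of varieties over $k\lser{t}$ to a theory with values in the bounded Robba ring. We construct such a refinement over every discretely valued field of mixed characteristic which is a union of Banach algebras satisfying a three circles inequality. This covers varieties over fraction fields of liftable domains, Noetherian or not, and, after perfection, over all valued fields of characteristic $p$. For arbitrary varieties, and coefficients whose completion has a Frobenius structure, we prove that the cohomology is finite dimensional and commutes with every extension of the base. We also show that base change can fail without Frobenius, for a line bundle on a smooth surface over $k\lser{t}$ whose classical rigid cohomology is zero.
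\end{abstract}

\tableofcontents

\section*{Introduction}\addcontentsline{toc}{section}{Introduction}

Berthelot's rigid cohomology treats the ground field as an abstract field of characteristic $p$. If that field carries a valuation, one would like the cohomology to record how a variety degenerates along it. Let $\V$ be a complete discrete valuation ring of mixed characteristic, with uniformiser $\pi$, residue field $k$ and fraction field $K$. The rigid cohomology of a $k\lser{t}$-variety is a vector space over the Amice ring $\ek$, the $p$-adic completion of $\V\pow{t}[t^{-1}]$ with $p$ inverted. To speak of monodromy one needs a structure over the bounded Robba ring $\ekd\subset\ek$, which consists of the series converging on some annulus $\eta\leq|t|<1$.

In \cite{LP1}, Lazda and P\'al used compactifications over $k\pow{t}$ to construct categories of coefficients $\Isoc(X/\ekd)$ and functorial cohomology groups $H^i_\rig(X/\ekd,E)$. They singled out three properties that these should have for $F$-isocrystals: finite dimensionality, bijectivity of Frobenius, and base change to $\ek$. They proved them for smooth curves in \cite{LP2}, and in higher dimensions, along with cohomological descent, in the monograph \cite{LP}. More recently Liu has obtained semistable reduction and finiteness with compact supports \cite{Liu1}, as well as a six functor formalism \cite{Liu2}. All of these results are over $k\lser{t}$.

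Two further questions are raised in the introduction to \cite{LP1}. The first is whether the theory can be formulated for valued fields of characteristic $p$ in general. The second is whether base change follows from a general statement about the analytic cohomology of a frame. We answer the first positively, and prove all three properties in that generality. For the second, we show that no such statement holds for arbitrary overconvergent connections.

Our starting point is that one property of $\ekd$ is enough. It is a union of Banach algebras $\K_\alpha$, whose norms are related to the $p$-adic absolute value by inequalities
$$\|a\|_\beta\leq C\|a\|_\alpha^{\epsilon}|a|^{1-\epsilon}.$$
We call a discretely valued field with such a structure an \emph{overconvergent field} (Definition \ref{ocalg}). Every flat, $\pi$-adically complete $\V$-algebra $R$ with $R/\pi$ a domain gives one, $\cE_R^\dagger$, whose residue field is the fraction field of $R/\pi$. For $R=\V$ this is $K$, and for $R=\V\pow{t}$ it is $\ekd$. One may also take $R=\V\pow{t_1,\ldots,t_n}$, or the Witt vectors of any perfect valuation ring. In the last case $R$ is usually not Noetherian, and for a valuation of rank one $\cE^\dagger_R$ is the extended bounded Robba ring of $p$-adic Hodge theory.

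A variety will mean a separated scheme of finite type over a field.

\begin{thrm}[\ref{cohdef}, \ref{descent}, \ref{scalars}, \ref{compare}]
Let $\K$ be an overconvergent field with residue field $\kappa$. For every $\kappa$-variety $X$ there is a category of coefficients $\Isoc(X/\K)$, and there are $\K$-vector spaces $H^i_\rig(X/\K,E)$ for $E\in\Isoc(X/\K)$. They are functorial in $X$ and in $\K$, and the cohomology satisfies Zariski and proper descent. One recovers Berthelot's theory when $\K$ is complete, and that of Lazda and P\'al when $\K=\ekd$.
\end{thrm}

\begin{thrm}[\ref{main}, \ref{frobbij}]
Suppose that the scalar extension of $E$ to the completion $\widehat\K$ admits a Frobenius structure, for some Frobenius lift on $\widehat\K$. Then $H^i_\rig(X/\K,E)$ is finite dimensional, and for every extension of overconvergent fields $\K\to\cL$, with residue extension $\kappa\to\kappa'$, the map
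$$H^i_\rig(X/\K,E)\otimes_\K\cL\longrightarrow H^i_\rig(X_{\kappa'}/\cL,E_\cL)$$
is an isomorphism. If $E$ is itself an $F$-isocrystal, the linearised Frobenius on its cohomology is bijective.
\end{thrm}

In particular, a variety over any valued field of characteristic $p$ has canonical finite dimensional cohomology over the overconvergent Witt vectors of the perfection (Corollary \ref{valued}).

It is natural to hope that the Frobenius structure could be replaced by the assumption that the classical cohomology of $X$ is finite dimensional. This is false, already in the setting of \cite{LP1}.

\begin{thrm}[\ref{counter}]
There are a smooth quasi-projective surface $X/k\lser{t}$ and an object $E\in\Isoc(X/\ekd)$ of rank one such that $H^i_\rig(X/\ek,\hat E)=0$ for all $i$, while $H^3_\rig(X/\ekd,E)$ is infinite dimensional.
\end{thrm}

Several other works go beyond a fixed complete base. Shiho \cite{Sh} proves generic overconvergence of relative rigid cohomology over a variety. Le Stum \cite{LS} constructs rigid cohomology over locally Noetherian bases and proves descent for it. Le Bras and Vezzani \cite{LBV} construct, with constant coefficients over perfectoid bases, a theory with values on the Fargues--Fontaine curve. Qin \cite{Qin} studies rigid cohomology through the arithmetic de Rham stack, and recovers finiteness over complete fields and overconvergence for constant coefficients over $\mathbb{F}_q\lser{t}$.

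Our definition is an elementary version of that stack, whose idea Qin traces to Scholze, and it is also close to Le Stum's overconvergent site. The proof of base change follows the plan of Kedlaya \cite{Kfin}, also used in \cite{LP2,LP}: fibre in curves, and descend unipotence from a complete field. We use Kedlaya's finiteness theorem and the local monodromy theorem as inputs. To work over a general base, we treat the affine line one radius at a time by a Fredholm argument, and we use that the generic point of a family is again an overconvergent field. Relative Robba rings are then not needed. We do not consider cohomology with compact supports.

\section{Overconvergent fields and dagger algebras}

In this section we introduce our base fields and the algebras over them. Rings are commutative. Norms are non-archimedean and submultiplicative, with $|p|=p^{-1}$, and $C$ denotes a constant that may change from line to line.

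\begin{defn}\label{ocalg}
An \emph{overconvergent algebra} is a normed $\Q_p$-algebra $(A,|\cdot|)$ written as a filtered union of Banach $\Q_p$-algebras $(A_\alpha,\|\cdot\|_\alpha)$, its \emph{steps}. We require that the inclusions $A_\alpha\to A_\beta\to A$ be continuous, and that for every $\alpha$ and $0<\epsilon<1$ there exist $\beta\geq\alpha$ and $C$ with
\begin{equation}\label{had}
\|a\|_\beta\leq C\|a\|_\alpha^\epsilon|a|^{1-\epsilon}\qquad(a\in A_\alpha).
\end{equation}
A linear map is \emph{bounded} if it sends each step continuously into a step. A morphism is a bounded ring homomorphism which is continuous for $|\cdot|$. An \emph{overconvergent field} is an overconvergent algebra which is a field, and on which $|\cdot|$ is a discrete absolute value.
\end{defn}

A complete discretely valued field is an overconvergent field with a single step. A finite projective $A$-module, being a summand of some $A^r$, has a norm and steps satisfying (\ref{had}), well defined up to equivalence. In particular finite projective $A$-algebras are overconvergent algebras.

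Topological terms refer to $|\cdot|$ unless a step is mentioned. We write $\widehat A$ for the completion, $A^\circ$ and $A^{\circ\circ}$ for the power bounded and the topologically nilpotent elements, and $\widetilde A=A^\circ/A^{\circ\circ}$. A family $(a_I)$ indexed by a subset of $\Z^n$ is \emph{tame} if $\|a_I\|_\alpha\leq C^{1+|I|}$ for some $\alpha$ and $C$. It is \emph{rapid} if $\|a_I\|_\alpha\leq C\eta^{|I|}$ for some $\alpha$, $C$ and $\eta<1$. Rapid families are summable in $A$.

\begin{lem}\label{basic}
Let $A$ be an overconvergent algebra.
\begin{enumerate}
\item Let $(a_I)$ be a tame family with $|a_I|\leq C\eta^{|I|}$, and let $\eta'>\eta>0$. Then $\|a_I\|_\beta\leq C'\eta'^{|I|}$ for some $\beta$ and $C'$. In particular the family is rapid if $\eta<1$.
\item The pair $(A^\circ,A^{\circ\circ})$ is Henselian, and $A\cap\widehat A^\times=A^\times$.
\end{enumerate}
\end{lem}

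\begin{proof}
The first part is (\ref{had}) with $\epsilon$ small. Applied to powers, it shows that each element of $A^{\circ\circ}$ is topologically nilpotent in some step. So power series over $\Z$ can be evaluated, within $A$, at elements of $A^{\circ\circ}$. Hence $1+A^{\circ\circ}$ consists of units of $A^\circ$, and every polynomial $T^n(T-1)+\sum_{i\leq n}a_iT^i$ with $a_i\in A^{\circ\circ}$ has a root in $1+A^{\circ\circ}$. This characterises Henselian pairs \cite[Tag 09XI]{St}. Finally, if $a\in A$ is invertible in $\widehat A$, then $|1-ab|<1$ for some $b\in A$, so $a\in A^\times$.
\end{proof}

Thus an overconvergent field is Henselian, and its finite extensions are overconvergent fields.

Now let $R$ be a flat, $\pi$-adically complete $\V$-algebra such that $R/\pi$ is a domain. Let $\cE_R$ be the completion of its fraction field for the $\pi$-adic absolute value. For $f\in R\setminus\pi R$ and $\rho>1$, let $\cE_{f,\rho}\subset\cE_R$ be the image of $R[1/p]\tate{z/\rho}$ under $z\mapsto f^{-1}$, with the quotient norm. Here $\tate{z/\rho}$ denotes series $\sum a_nz^n$ with $|a_n|\rho^n\to0$.

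\begin{prop}\label{ER}
The filtered union $\cE_R^\dagger=\bigcup_{f,\rho}\cE_{f,\rho}$ is an overconvergent field, with completion $\cE_R$ and residue field $\mathrm{Frac}(R/\pi)$.
\end{prop}

\begin{proof}
Let $0\neq a=\sum a_nf^{-n}$ and $M=\max|a_n|\rho^n\geq|a|$. Take $N\geq0$ minimal with $M\rho^{-N}\leq|a|$, so that $\rho^N\leq\rho M/|a|$. Write
$$a=a'f^{-N}+\sum_{n>N}a_nf^{-n},\qquad a'\in R[1/p].$$
For $n>N$ we have $|a_n|\leq|a|\rho^{N-n}$, and therefore $|a'|\leq|a|$. This expression gives
$$\|a\|_{f,\rho^\epsilon}\leq|a|\rho^{\epsilon N}\leq\rho^\epsilon M^\epsilon|a|^{1-\epsilon},$$
which proves (\ref{had}). Since $\cE_R^\dagger$ is dense in the field $\cE_R$, it is a field by Lemma \ref{basic}.
\end{proof}

For an overconvergent algebra $A$, let $A\weak{z_1,\ldots,z_n}$ be the ring of power series with rapid coefficients. We give it the Gauss norm and the steps $A_\alpha\tate{z/\rho}$, $\rho>1$. It is an overconvergent algebra: apply (\ref{had}) to each coefficient and replace $\rho$ by $\rho^\epsilon$. By Lemma \ref{basic}(1), applied to monomials, the extensions of a morphism $A\to B$ to $A\weak{z}$ correspond to the elements of $(B^\circ)^n$. We define $A\weak{z^{\pm1}}$ in the same way.

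\begin{exa}\label{examples}
\begin{enumerate}
\item For $R=\V\pow{t}$, the union $\bigcup_\rho\cE_{t,\rho}=\ekd$ is already an overconvergent field. Each $f^{-1}$ is power bounded in it, so these steps are cofinal and $\cE_R^\dagger=\ekd$.
\item Let $\kappa$ be a perfect valued field of characteristic $p$, of any rank, with valuation ring $\kappa^+$. Take $R=W(\kappa^+)$. For the same reason it suffices to use Teichm\"uller elements $f$, and $\cE_R^\dagger$ is
$$\cE^\dagger(\kappa)=\Big\{\sum_{n\gg-\infty}p^n[a_n]\ \Big|\ \exists\,c\in\kappa^+\setminus\{0\}\text{ with }c^{1+|n|}a_n\in\kappa^+\text{ for all }n\Big\}.$$
This is functorial in the valued field $\kappa$, and so has a canonical Frobenius.
\end{enumerate}
\end{exa}

From now on $\K$ is an overconvergent field with residue field $\kappa$, and $W_n=\K\weak{x_1,\ldots,x_n}$. The steps of $W_n$ need not be Noetherian. The following takes the place of Fulton's theorem \cite{Fu}.

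\begin{prop}\label{division}
Every ideal $\mathfrak a\subset W_n$ is finitely generated, and principal if $n=1$. It is the kernel of a bounded $\K$-linear projector of $W_n$ which does not increase the Gauss norm.
\end{prop}

\begin{proof}
Order the monomials $x^I$ by $w\cdot I$, where $w$ has positive, $\Q$-linearly independent entries. Choose $g_1,\ldots,g_s\in\mathfrak a\cap W_n^\circ$ lifting a Gr\"obner basis of the image of $\mathfrak a\cap W_n^\circ$ in $\kappa[x]$, with $s\leq1$ if $n=1$. Let $x^{\nu_i}$ be the leading monomial of $\tilde g_i$, and scale $g_i$ so that its coefficient is $1$.

Assigning each monomial to the first $x^{\nu_i}$ dividing it, if there is one, we write $f=\sum q_i(f)x^{\nu_i}+r_0(f)$. Put $Tf=\sum q_i(f)(x^{\nu_i}-g_i)$. Consider the norms
$$\Big|\sum a_Ix^I\Big|_\rho=\max|a_I|\rho^{w\cdot I},\qquad\Big\|\sum a_Ix^I\Big\|_{\alpha,\rho}=\max\|a_I\|_\alpha\rho^{w\cdot I}.$$
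For $\rho>1$ close to $1$ we have $|x^{\nu_i}-g_i|_\rho<\rho^{w\cdot\nu_i}$, so $T$ has norm less than $1$ for $|\cdot|_\rho$. It is continuous for $\|\cdot\|_{\alpha,\rho}$ when $\alpha$ is large. Applying (\ref{had}) to each coefficient, we find $\beta$ and $\eta<1$ with $\|T^jf\|_{\beta,\rho}\leq C\eta^j\|f\|_{\alpha,\rho}$. Thus $S=\sum_jT^j$ is bounded, does not increase the Gauss norm, and
$$f=\sum q_i(Sf)g_i+r_0(Sf).$$
If $f\in\mathfrak a$, then $r_0(Sf)$ lies in $\mathfrak a$ and has no monomial divisible by any $x^{\nu_i}$. It must vanish, since otherwise we could scale it to norm $1$ and reduce. So the $g_i$ generate $\mathfrak a$, and $r_0S$ is the required projector.
\end{proof}

Hence ideals of $W_n$ are closed, and $W_n/\mathfrak a$ with the quotient norms satisfies (\ref{had}). We call the overconvergent $\K$-algebras of this form \emph{dagger algebras}. The completion of a dagger algebra $B$ is the affinoid $\widehat\K$-algebra with the same presentation. So $\widetilde B$ is a reduced $\kappa$-algebra of finite type, and $B^\circ$ is the unit ball of the spectral seminorm \cite[6.2.3, 6.3.4]{BGR}.

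Morphisms from $W_n/\mathfrak a$ to an overconvergent $\K$-algebra $A$ correspond to the zeros of $\mathfrak a$ in $(A^\circ)^n$. This universal property has the following consequences. Dagger algebras have finite colimits, given by the usual presentations. An extension $\K\to\cL$ gives a functor $B\mapsto B_\cL$ preserving them. If $B$ is a dagger algebra, then so are all finite projective $B$-algebras, whose pushouts are ordinary tensor products, and so are $B\weak{z}$, $B\weak{z^{\pm1}}$ and
$$B\weak{f}=B\weak{z}/(z-f),\qquad B\weak{1/f}=B\weak{z^{-1}}/(1-fz^{-1}).$$

\section{Rigid cohomology over overconvergent fields}

We now define the theory, and prove descent and functoriality in $\K$. Let $\cC_\K$ be the category opposite to that of dagger algebras, with objects written $\Sp B$. We give it the topology generated by the following families, which are stable under pullback:
\begin{itemize}
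\item the empty cover of $\Sp 0$;
\item the Laurent covers $\{\Sp B\weak{f},\Sp B\weak{1/f}\}$ of $\Sp B$, for $f\in B$;
\item the maps $\Sp B[T]/(g)\to\Sp B$, for $g\in B^\circ[T]$ monic of positive degree.
\end{itemize}
A $\kappa$-variety $X$ defines a presheaf $X^\sharp(B)=X(\widetilde B)$. The localised site $\cC_\K/X^\sharp$ consists of pairs $(B,\xi)$ with $\xi\in X(\widetilde B)$, and we set $\cO(B,\xi)=B$.

\begin{defn}\label{cohdef}
An \emph{overconvergent isocrystal} on $X/\K$ is a presheaf $E$ of $\cO$-modules on $\cC_\K/X^\sharp$ such that each $E(B,\xi)$ is finite projective, and $E(B,\xi)\otimes_BB'\to E(B',\xi')$ is an isomorphism for every morphism of the site. These form the category $\Isoc(X/\K)$. We define $\RG_\rig(X/\K,E)$ and $H^i_\rig(X/\K,E)$ as the cohomology of $E$ on this site.
\end{defn}

Both the category and the cohomology are visibly functorial in $X$.

\begin{lem}\label{acyclic}
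An overconvergent isocrystal is a sheaf, and has no higher cohomology on any $(B,\xi)$.
\end{lem}

\begin{proof}
We first check that the augmented \v{C}ech complexes of the generating covers are exact. By projectivity we may take $E=\cO$. The first type of cover is trivial, and the third is faithfully flat descent. For the second we need exactness of
$$0\to B\to B\weak{f}\oplus B\weak{1/f}\to B\weak{z^{\pm1}}/(z-f)\to0.$$
Injectivity follows from Tate's theorem for $\widehat B$. The rest follows, as in Tate's proof, from the exact sequence
$$0\to B\to B\weak{z}\oplus B\weak{z^{-1}}\to B\weak{z^{\pm1}}\to0$$
and the equality $(z-f)B\weak{z}+(1-fz^{-1})B\weak{z^{-1}}=(z-f)B\weak{z^{\pm1}}$.

An abelian presheaf with this exactness property is a sheaf. If we embed it in an injective sheaf, the presheaf quotient has the same property. Dimension shifting now gives the vanishing.
\end{proof}

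\begin{prop}\label{descent}
Rigid cohomology satisfies descent for finite Zariski covers and for proper hypercovers. Pullback along a universal homeomorphism of varieties induces an isomorphism on cohomology.
\end{prop}

\begin{proof}
The topos of $\cC_\K$ is coherent, so it has enough points by Deligne's theorem \cite[VI.9.0]{SGA}. Let $V$ be the stalk of $B\mapsto\widetilde B$ at a point. It is a reduced $\kappa$-algebra, and it is non-zero because of the empty cover.

Let $a,b\in B^\circ$. On $B\weak{a/p}$ we have $\tilde a=0$. On $B\weak{p/a}$ the element $a$ is invertible, and on each member of the Laurent cover attached to $b/a$ one of $\tilde a,\tilde b$ divides the other. So divisibility in $V$ is total, and $V$, being reduced, is a valuation ring. The third type of cover shows that its fraction field is algebraically closed.

As $X$ is of finite presentation, the stalk of $X^\sharp$ is $X(V)$. Zariski covers are surjective on $V$-points because $V$ is local. Proper surjections are surjective on $V$-points by the valuative criterion, and universal homeomorphisms are bijective on them. Since $X\mapsto X^\sharp$ preserves finite limits, the three kinds of diagram in the statement sheafify to covers, hypercovers and isomorphisms.
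\end{proof}

\begin{prop}\label{scalars}
An extension $\K\to\cL$, with residue extension $\kappa\to\kappa'$, induces a functor $E\mapsto E_\cL$ from $\Isoc(X/\K)$ to $\Isoc(X_{\kappa'}/\cL)$, and maps
$$\RG_\rig(X/\K,E)\otimes_\K\cL\to\RG_\rig(X_{\kappa'}/\cL,E_\cL).$$
These are natural in $(X,E)$ and transitive in the extension.
\end{prop}

\begin{proof}
The functor $\Sp B\mapsto\Sp B_\cL$ preserves finite limits and the generating covers, so it defines a morphism of ringed topoi. We claim that the inverse image of $X^\sharp$ is $X_{\kappa'}^\sharp$, already as a presheaf.

Fix a dagger $\cL$-algebra $B'$. The dagger $\K$-algebras $B$ with a morphism to $B'$ form a filtered category, since it has finite colimits. The map $\colim\widetilde B\to\widetilde{B'}$ is surjective, as one sees from $B=W_1$. If $b\in B^\circ$ maps into $B'^{\circ\circ}$, then $B\to B'$ factors through some $B\weak{b^m/p}$, where $\tilde b=0$. So the map is bijective, and $\colim X(\widetilde B)=X(\widetilde{B'})$, which is the claim.

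Localising gives a morphism of ringed topoi, natural in $X$. We let $E_\cL$ be the pullback of $E$. Its value at $(B',\xi')$ is $E(B,\xi)\otimes_BB'$ for any $(B,\xi)$ inducing $\xi'$, so it is an isocrystal.
\end{proof}

We write $\hat E=E_{\widehat\K}$. A \emph{Frobenius lift} is an endomorphism $\sigma$ of the overconvergent field $\K$ inducing the $q$-power map on $\kappa$, for some power $q$ of $p$. Extending scalars along $\sigma$ and pulling back by the relative Frobenius of $X$ defines a functor $F^*$. An \emph{$F$-isocrystal} is an isocrystal with an isomorphism $F^*E\cong E$.

\section{De Rham complexes and comparison with frames}

The purpose of this section is to compute the groups just defined. A \emph{chart} is an affine variety $X$ with a morphism $x:X\to\A^n_\kappa$ which is either a closed immersion or \'etale. Put
$$P(B)=\{(\xi,b)\in X(\widetilde B)\times(B^\circ)^n\mid x(\xi)=\tilde b\}.$$
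The group $D(B)=(B^{\circ\circ})^n$ acts freely on $P(B)$ by translation, with quotient $X^\sharp(B)$.

If $x$ is a closed immersion, cut out by the reductions of $g_1,\ldots,g_s\in\K^\circ[x]$, then $P$ is the increasing union of the
$$P_m=\Sp A_m,\qquad A_m=W_n\weak{g_1^m/p,\ldots,g_s^m/p}.$$
If $x$ is \'etale, write $\cO(X)=\kappa[x,y_1,\ldots,y_s]/(\tilde g_1,\ldots,\tilde g_s)$ with $\det(\partial\tilde g_i/\partial y_j)$ invertible. By Lemma \ref{basic}(2), $P$ is represented by $A=W_{n+s}/(g_1,\ldots,g_s)$. In this case we put $A_m=A$ and $P_m=P$ for all $m$.

The group $D$ is the union of the subgroups $D_m=\Sp\K\weak{z}\weak{z_1^m/p,\ldots,z_n^m/p}$, and $D_m$ preserves $P_m$. The action gives commuting derivations $\partial_1,\ldots,\partial_n$ of $A_m$. By Lemma \ref{basic}(1), the functions on $\Sp B\times D_m$ are the series $\sum b_Iz^I$ such that $(b_I)$ is tame and $|b_I|r^{|I|}$ is bounded for some $r>p^{-1/m}$.

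Since $X^\sharp=P/D$, an isocrystal is the same as a compatible system of $D_m$-equivariant finite projective $A_m$-modules $M_m$. As usual in characteristic zero, an equivariant structure is an integrable connection whose Taylor series $\sum_I(\partial^Ie/I!)z^I$ is a section over $P_m\times D_m$ for each $e\in M_m$.

For any integrable connection, the family $(\partial^Ie/I!)$ is tame. Indeed, if we write $M_m$ as a quotient of $W_N^r$, each $\partial_i$ lifts to a first order differential operator, and this is a continuous endomorphism of every sufficiently large step. For an \'etale chart, therefore, isocrystals are the finite projective $A$-modules $M$ with an integrable connection such that
\begin{equation}\label{conv}
|\partial^Ie/I!|\,\eta^{|I|}\to0\qquad\text{for all }e\in M\text{ and }\eta<1.
\end{equation}
This condition involves only the norm $|\cdot|$. We write $\DR(M)$ for the Koszul complex of $\partial_1,\ldots,\partial_n$ on $M$.

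\begin{prop}\label{derham}
On a chart there is an isomorphism $\RG_\rig(X/\K,E)\cong\Rlim_m\DR(M_m)$. It is compatible with extension of scalars, and with morphisms of charts lying over coordinate projections. For an \'etale chart the right hand side is $\DR(M)$.
\end{prop}

\begin{proof}
We use the double complex argument of \cite{BdJ}. The \v{C}ech nerve of $P\to X^\sharp$ is $P\times D^\bullet$. By Lemma \ref{acyclic}, the left hand side is thus $\Rlim_mE(P_m\times D_m^\bullet)$.

Fix $m$, and regard $P_m\times D_m^{j+1}$ as the space of tuples $(u_0,\ldots,u_j,u)$ of points of $P_m$ in a single $D_m$-orbit. Let $C^{j,\bullet}$ be the de Rham complex, in the variable $u$, of the value of $E$ on this space. In the coordinate $z=u-u_0$ it is $E(P_m\times D_m^j)$ tensored with the relative de Rham complex of $D_m$. Termwise integration shows that it resolves $E(P_m\times D_m^j)$.

On the other hand, $C^{\bullet,i}$ is a sum of $\binom ni$ copies of the \v{C}ech complex of the map $(u_0,u)\mapsto u$. This map has a section, so $C^{\bullet,i}$ resolves $\DR(M_m)^i$. We obtain quasi-isomorphisms
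$$E(P_m\times D_m^\bullet)\to\mathrm{Tot}\,C^{\bullet,\bullet}\leftarrow\DR(M_m),$$
which are natural in $m$, in the chart and in $\K$.
\end{proof}

\begin{theo}\label{compare}
If $\K$ is complete, then $\Isoc(X/\K)$ and $H^i_\rig(X/\K,E)$ are those of Berthelot. If $\K=\ekd$, they are those of Lazda and P\'al.
\end{theo}

\begin{proof}
We treat $\ekd$. The complete case is the same with $t$ omitted, using the adic description in \cite[\S1]{LP1}.

Let $X\subset\A^n$ be closed, cut out by the reductions of $g_j\in\V\pow{t}[x]$. Take the frame $(X,Y,\mathfrak P)$ with $\mathfrak P=(\widehat{\mathbb P}^1_{\V\pow{t}})^n$ and $Y$ the closure of $X$. The tube $]X[_{\mathfrak P}$ is the union of the closed sets $T_m$ of points whose maximal generisation satisfies $|t|\geq1$, $|x_i|\leq1$ and $|g_j^m/p|\leq1$. Each $T_m$ lies in the relative interior of the next. By the compactness argument of \cite[Proposition 2.6]{LP1}, the affinoids
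$$|t|\geq\rho^{-1},\quad|x_i|\leq\rho,\quad|g_j^m/p|\leq\rho\qquad(1<\rho\in p^\Q)$$
are cofinal among the neighbourhoods of $T_m$. The colimit of their rings of functions is $A_m$. So coherent sheaves on the germ $T_m$ correspond to finite $A_m$-modules, and have no higher cohomology. The tubes in $\mathfrak P^{j+1}$ are described in the same way by the $P_m\times D_m^j$. Hence overconvergent stratifications are equivariant structures.

A finite $A_m$-module with connection is projective. Indeed, it becomes projective over the smooth affinoid algebra $\widehat A_m$, so its Fitting ideals satisfy $\mathfrak a\widehat A_m=\mathfrak a^2\widehat A_m$. Ideals of $A_m$ are closed, so $\mathfrak a=\mathfrak a^2$ is generated by an idempotent.

By \cite[Theorem 5.9]{LP1} the two categories therefore agree on $X$, and both cohomologies are $\Rlim_m\DR(M_m)$. This is compatible with coordinate projections, and hence, using graphs, with all morphisms of affine varieties.

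For general $X$, both categories are the limit of the categories attached to the affine varieties over $X$. For that of \cite{LP1} this is Zariski locality. For ours it holds because $(B,\xi)$ factors canonically through the affine variety $\Spec\widetilde B$. Finally, choose a finite affine cover of $X$ with closed embeddings in affine spaces, and embed the intersections in the products. Both cohomologies are computed by the resulting \v{C}ech complex of complexes $\Rlim_m\DR(M_m)$. For ours this follows from Propositions \ref{descent} and \ref{derham}. For theirs it follows from Lemma 4.4 and the independence of the frame (Theorems 4.5 and 5.12) in \cite{LP1}, applied to the products of a frame for $X$ with the frames above. For non-embeddable $X$ their theory is obtained by this same descent.
\end{proof}

\begin{rem}\label{liftrem}
Suppose that $X$ is the reduction of an affine scheme \'etale over $\A^n_{\V\pow{t}[1/t]}$. Then $A$ is the ring of overconvergent functions on the frame given by a compactification of that scheme. By the strong fibration theorem \cite[Proposition 4.1]{LP1}, the tube of the diagonal is $P\times D$. So overconvergence of a connection on this frame is condition (\ref{conv}).
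\end{rem}

We will also need a Gysin isomorphism. The proof adapts the graph construction from the theory of $D$-modules.

\begin{prop}\label{gysin}
Let $X$ be an \'etale chart, $Z=\{x_1=0\}$ and $U=X\setminus Z$. The cone of $\RG_\rig(X/\K,E)\to\RG_\rig(U/\K,E)$ is isomorphic to $\RG_\rig(Z/\K,E)[-1]$, compatibly with extension of scalars.
\end{prop}

\begin{proof}
The modules attached to $X$, $U$ and $Z$ are
$$M=M\weak{z}/(x_1-z),\qquad M\weak{z^{\pm1}}/(x_1-z),\qquad M/x_1M.$$
On the first two, $\partial_1$ is induced by $\partial_1+\partial_z$. The elements $x_1$ and $x_1-z$ are non-zero-divisors, because $\widehat A$ comes from a flat formal lift of $X$ and their reductions are non-zero-divisors. The cone is therefore a shift of the Koszul complex of $x_1-z,\ \partial_1+\partial_z,\ \partial_2,\ldots,\partial_n$ on $N=M\weak{z^{\pm1}}/M\weak{z}$.

Define $\tau=\exp(z\partial_1)$ on $N$ by
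$$\tau\Big(\sum_{i\geq1}e_iz^{-i}\Big)=\sum_{i\geq1}\Big(\sum_{j\geq0}\frac{\partial_1^je_{i+j}}{j!}\Big)z^{-i}.$$
Continuity of the Taylor maps gives $|\partial_1^je/j!|\leq C_\eta\eta^{-j}|e|$ for every $\eta<1$. So the tame family $(\partial_1^je_{i+j}/j!)_{i,j}$ is rapid by Lemma \ref{basic}(1). Thus $\tau$ is well defined, with inverse $\exp(-z\partial_1)$. It commutes with $\partial_2,\ldots,\partial_n$, and
$$\tau(x_1-z)=x_1\tau,\qquad\tau(\partial_1+\partial_z)=\partial_z\tau.$$
We may therefore replace the first two operators by $x_1$ and $\partial_z$. Now $\partial_z$ is injective on $N$ with cokernel $Mz^{-1}$, and $x_1$ is injective on $M$. What remains is $\DR(M/x_1M)[-1]$.
\end{proof}

\section{Base change on the affine line}

In this section we prove base change for $\A^1$. We will need finite extensions of $\K$ to which a Frobenius lift may not extend, so we work with the following class of coefficients.

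\begin{defn}\label{potF}
An object $E\in\Isoc(X/\K)$ is \emph{potentially Frobenius} if there are
\begin{itemize}
\item a complete discretely valued extension $\Omega$ of $\K$, with residue field an algebraic closure $\bar\kappa$ of $\kappa$;
\item a closed subfield $\Omega_0\subset\Omega$ of finite index, with the same residue field and with a Frobenius lift;
\end{itemize}
such that $E_\Omega$ is the scalar extension of an $F$-isocrystal on $X_{\bar\kappa}/\Omega_0$.
\end{defn}

This property is preserved by pullback. It is also preserved by a finite extension $\K'/\K$, on replacing $\Omega$ by a compositum $\Omega\K'$.

If $L$ is complete with Frobenius lift $\sigma$, let $L^{\mathrm{ac}}$ be the completed maximal unramified extension of $\colim_\sigma L$. It has a Frobenius lift and the same value group as $L$, and its residue field is an algebraic closure of that of $L$. Taking $\Omega=\Omega_0=\widehat\K^{\mathrm{ac}}$ shows that $E$ is potentially Frobenius whenever $\hat E$ admits a Frobenius structure.

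Put $\cA=\K\weak{x}$ and $\cB=\K\weak{x^{\pm1}}$. We call a bounded $\K$-linear endomorphism of a finite free $\cA$- or $\cB$-module \emph{Fredholm} if it has a bounded inverse modulo operators of finite rank.

\begin{lem}\label{fred}
Let $\Delta$ be a Fredholm operator on $\cA^r$, and $\Lambda$ an overconvergent $\K$-algebra. Then $\Delta$ extends to $(\Lambda\weak{x})^r$, and its kernel and cokernel there are obtained from those on $\cA^r$ by applying $\otimes_\K\Lambda$.
\end{lem}

\begin{proof}
Any bounded operator $T$ extends by $\sum\lambda_{n,i}x^ne_i\mapsto\sum\lambda_{n,i}T(x^ne_i)$. The sum converges because, for each $\rho>1$, the $T(x^ne_i)$ lie in a single step and have norm $O(\rho^n)$ there. The extension respects composition.

Since $\K$ is a field, $\cA^r\otimes_\K\Lambda$ injects into $(\Lambda\weak{x})^r$. A finite dimensional subspace $V\subset\cA^r$ is cut out by linear equations each involving finitely many coefficients, and the same equations cut out $V\otimes_\K\Lambda$. So the extension of an operator of finite rank has image in $\cA^r\otimes_\K\Lambda$. It follows that $\Delta$ is bijective on the quotient $(\Lambda\weak{x})^r/(\cA^r\otimes_\K\Lambda)$.
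\end{proof}

The next lemma passes from the circle to the disc by truncation, as in Robba's index theory \cite{Ro}.

\begin{lem}\label{toeplitz}
Let $G$ be an $r\times r$ matrix over $\cA$. If $\Delta=\partial_x+G$ is Fredholm on $\cB^r$, then it is Fredholm on $\cA^r$.
\end{lem}

\begin{proof}
Let $h$ be an inverse on $\cB^r$ modulo finite rank, and let $\Pi:\cB^r\to\cA^r$ delete the negative powers of $x$. Then $\Pi\Delta-\Delta\Pi=\Pi G(1-\Pi)$. On $\cA^r$, modulo finite rank, we get
$$(\Pi h)\Delta\equiv1,\qquad\Delta(\Pi h)\equiv1-T,\qquad\text{where }T=\Pi G(1-\Pi)h.$$
It is enough to show that $1-T$ is Fredholm.

Choose $\lambda>\mu>1$ such that the coefficients of $G$ satisfy $\|G_m\|_\alpha\leq C\lambda^{-m}$. The coefficient of $x^m$ in $\Pi G(1-\Pi)f$ is $\sum_{n<0}G_{m-n}f_n$. So $T$ maps $\cA^r$ boundedly into $\cA_\mu^r$, where $\cA_\mu=\bigcup_\beta\K_\beta\tate{x/\mu}$. Moreover, as $h$ is bounded, the matrix of $T$ on monomials satisfies $\|T_{mn}\|_\beta\leq C\lambda^{-m}\mu^n$ for some $\beta$.

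Deleting finitely many rows changes $T$ by an operator of finite rank, and gives an operator $T'$ of norm less than $1$ on $\K_\beta\tate{x/\mu}^r$. The inverse $U$ of $1-T'$ on this module is $\K_\beta$-linear. It extends by scalars to all later steps of $\K$, and so to a bounded inverse on $\cA_\mu^r$. Then $1+UT'$ is a bounded inverse of $1-T'$ on $\cA^r$.
\end{proof}

We now descend unipotence. The approximation of horizontal sections by polynomials in the connection is due in this context to Kedlaya \cite[\S5]{Kfin}; see also \cite{LP2,Liu1}.

\begin{lem}\label{unip}
Let $M$ be a free $\cB$-module of rank $r$ with connection, and put $\theta=x\partial_x$. Suppose that, for some complete extension $\Omega$ of $\K$, the module $M_\Omega=M\otimes\Omega\weak{x^{\pm1}}$ has a basis on which $\theta$ acts by a constant nilpotent matrix. Then so does $M$, and $\theta$ is Fredholm on $M$.
\end{lem}

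\begin{proof}
Let $V$ be the $\Omega$-span of the given basis, and $N=\theta|_V$. Put
$$b_j(T)=\prod_{0<|i|\leq j}(1-T/i)=\pm\binom{T-1}{j}\binom{T+j}{j}.$$
For $n\in\Z$, the coefficient of $S^l$ in $b_j(n+S)$ has absolute value at most $j^l$. This follows from $\binom{n+S}{j}=\sum_i\binom{n}{j-i}\binom Si$ and $\binom Si=\pm\frac Si\prod_{0<s<i}(1-S/s)$. Let $c_j$ be the truncation of $b_j^{-r}$ modulo $T^r$, and $Q_j=c_jb_j^r$. Then
$$Q_j(N)=1,\qquad Q_j(n+N)=0\ \ (0<|n|\leq j),\qquad|Q_j(n+N)|\leq Cj^{2r}\ \ (n\in\Z).$$

Take $e\in M$ and write $e=\sum e_nx^n$, with $e_n\in V$ and $|e_n|\leq C\eta^{|n|}$ for some $\eta<1$. Then $|Q_j(\theta)e-e_0|\leq Cj^{2r}\eta^j$. The sequence $Q_j(\theta)e$ is tame in $M$, because $Q_j$ has degree $O(j)$ and coefficients of absolute value at most $C^j$. By Lemma \ref{basic}(1) its successive differences are rapid. Hence $e_0\in M$.

The map $e\mapsto e_0$ is continuous, and $M\otimes_\K\Omega$ is a dense subspace of $M_\Omega$. Therefore $V_0=V\cap M$ satisfies $V_0\otimes_\K\Omega=V$. The determinant of a basis of $V_0$, relative to a basis of $M$, is a unit in $\Omega\tate{x^{\pm1}}$. So it has a single dominant monomial, and is a unit in $\cB$. Thus $M=V_0\otimes_\K\cB$. An inverse of $\theta$ modulo finite rank is $\sum e_nx^n\mapsto\sum_{n\neq0}(n+N)^{-1}e_nx^n$, which is bounded since $(n+N)^{-1}$ grows polynomially.
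\end{proof}

\begin{prop}\label{line}
Let $M$ be the $\cA$-module of a potentially Frobenius isocrystal on $\A^1_\kappa$. Then $H^i(\DR(M))$ is finite dimensional, and for every overconvergent $\K$-algebra $\Lambda$ we have
$$H^i(\DR(M))\otimes_\K\Lambda\cong H^i(\DR(M\otimes_\cA\Lambda\weak{x})).$$
\end{prop}

\begin{proof}
By Proposition \ref{division}, $M$ is free. Its connection matrix converges on a disc of radius $\rho_0>1$. The rings $\K\weak{x}$ and $\Lambda\weak{x}$ are the unions, as $\rho\in p^\Q$ decreases to $1$, of the rings of overconvergent series on $|x|\leq\rho$. So it suffices to prove base change on each such disc with $\rho$ close to $1$. For a given $\rho$ we may replace $\K$ by a finite extension $\K'$, and $\Lambda$ by $\Lambda\otimes_\K\K'$. After rescaling $x$, Lemmas \ref{fred} and \ref{toeplitz} reduce us to showing that the connection is Fredholm on the circle $|x|=\rho$.

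Put $s=1/x$. The local monodromy theorem \cite{An,Kmon,Me} says that a $(\varphi,\nabla)$-module over the Robba ring of $\Omega_0$ becomes unipotent over the Robba ring attached to some finite separable extension $\bar\kappa\lser{u}/\bar\kappa\lser{s}$. We apply it at infinity to the $F$-isocrystal in Definition \ref{potF}. Since $ds/du\neq0$, Hensel's lemma lets us change $u$ so that $s$ is a polynomial in $u$, with lowest term $u^e$. After a finite extension of $\K$ and $\Omega$, this polynomial lifts to
$$\phi(u)=u^e(1+u\psi(u)),\qquad\psi\in\K^\circ[u].$$
The bounded Robba ring over $\Omega$ is Henselian, so its unramified extension with the given residue extension is the one defined by $s=\phi(u)$. Thus, on some annulus $\delta<|u|<1$, the module $\phi^*M_\Omega$ has a basis on which $u\partial_u$ acts by a constant nilpotent matrix. Increase $\delta$ so that $\phi'$ has no zeros on this annulus.

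Let $1<\rho<\min(\rho_0,\delta^{-e})$, and enlarge $\K$ to contain $c$ with $|c|^e=\rho^{-1}$. In the coordinates $v=u/c$ and $w=s/c^e$, the cover is given by the vanishing of
$$g=v^e(1+cv\psi(cv))-w.$$
By the universal property, $\K\weak{v^{\pm1}}=\K\weak{w^{\pm1}}\weak{v}/(g)$. The reduction of $g$ is $v^e-w$. Apply Lemma \ref{basic}(2) to the reversed polynomial, whose leading coefficient is the unit $-w$. This factors $g$ as a monic polynomial of degree $e$ in $v$ times a unit of $\K\weak{w^{\pm1}}\weak{v}$. Hence $\K\weak{v^{\pm1}}$ is finite free over $\K\weak{w^{\pm1}}$. Also $dw/dv$ is a unit, by the choice of $\delta$.

By Lemma \ref{unip}, $v\partial_v$ is Fredholm on $M\otimes\K\weak{v^{\pm1}}$, and hence so is $\partial_w$. The normalised trace exhibits $M\otimes\K\weak{w^{\pm1}}$ as a direct summand, compatibly with $\partial_w$. So the connection is Fredholm on the circle $|x|=\rho$, and base change follows.

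Finite dimensionality follows by taking $\Lambda=\Omega$ and using finiteness over $\Omega_0$ \cite[Theorem 1.2.1]{Kfin}.
\end{proof}

\section{Finite dimensionality and base change in general}

We can now treat arbitrary varieties. We will use the following known results.
\begin{enumerate}
\item[(a)] A smooth variety of pure dimension $d$ over a field of characteristic $p$ has a dense open subset which is finite \'etale over $\A^d$ \cite{Ket}.
\item[(b)] Over a complete field with a Frobenius lift, a finite module with integrable connection and Frobenius structure on the dagger algebra of a smooth affine variety is an overconvergent $F$-isocrystal \cite[Th\'eor\`eme 2.5.7]{Be}.
\item[(c)] Over such a field, the rigid cohomology of an overconvergent $F$-isocrystal on any variety is finite dimensional \cite[Theorem 1.2.1]{Kfin}.
\item[(d)] A variety over an algebraically closed field has a proper hypercover by smooth varieties \cite{dJ}.
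\end{enumerate}

\begin{theo}\label{main}
Let $X$ be a $\kappa$-variety and let $E\in\Isoc(X/\K)$ be potentially Frobenius. Then each $H^i_\rig(X/\K,E)$ is finite dimensional, and for every extension of overconvergent fields $\K\to\cL$ the map
$$H^i_\rig(X/\K,E)\otimes_\K\cL\to H^i_\rig(X_{\kappa'}/\cL,E_\cL)$$
is an isomorphism.
\end{theo}

\begin{proof}
Let $Q(X)$ be the cone of the map in Proposition \ref{scalars}. It satisfies Mayer--Vietoris. If $\cL/\K$ is finite, then $Q(X)=0$ for affine $X$ by Proposition \ref{derham}, and so for all $X$. Consequently, in proving a vanishing statement about $Q$, we may replace $\K$ by a finite extension and $\cL$ by a compositum. In particular we may make any finite extension of $\kappa$.

We first show that $Q(X)=0$ for $X$ smooth of pure dimension $d$. We use induction on $d$, for all $\K$, $\cL$ and $E$ at once. If $d=0$ we may assume that $X$ consists of rational points, and the claim is clear. So let $d>0$.

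\medskip\noindent\emph{Step 1: $Q(X)\cong Q(U)$ for every dense open $U\subset X$.}
If $Z=X\setminus U$ is a smooth divisor, this follows locally from Proposition \ref{gysin} and the induction hypothesis, and then globally from Mayer--Vietoris. If $Z$ is smooth of higher codimension, it is locally contained in a smooth divisor $H$, and both $Q(X)$ and $Q(U)$ map isomorphically to $Q(X\setminus H)$. In general, after a finite extension of $\kappa$, the set $Z$ has a finite filtration by closed subsets with smooth differences, and we remove these in turn.

\medskip\noindent\emph{Step 2: reduction to $\A^d$.}
By Step 1 and (a) we may assume that $X$ is finite \'etale over $\A^d$. By Lemma \ref{basic}(2), $\cO(X)$ lifts to a finite \'etale $W_d^\circ$-algebra, and this algebra with $p$ inverted represents the functor $P$ of the chart. So $A$ is finite \'etale over $W_d$. The module $M$ of $E$ is then finite projective over $W_d$, and still satisfies (\ref{conv}). It defines an isocrystal on $\A^d$ with the same de Rham complex. This pushforward commutes with extension of scalars. It preserves Frobenius structures over $\Omega_0$, because the relative Frobenius of an \'etale map is an isomorphism. So we may take $X=\A^d$.

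\medskip\noindent\emph{Step 3: the generic fibre.}
Write the coordinates as $(y,x)$, with $y=(y_1,\ldots,y_{d-1})$. Let $S$ run over the non-empty affine open subsets of $\A^{d-1}_\kappa$, and let $A_S$ be the algebra of the chart $S$, with the Gauss norm. The transition maps are isometric, so
$$\K_1=\colim_SA_S\qquad\text{and}\qquad\Lambda=\colim_S(A_S)_\cL$$
are overconvergent algebras. By Lemma \ref{basic}(2), $\K_1$ is an overconvergent field with residue field $\kappa(y)$. Define $\Omega_1$ and $\Omega_{0,1}$ from $\Omega$ and $\Omega_0$ in the same way. The opens $S_{\bar\kappa}$ are cofinal among those used for these two fields. We extend the Frobenius lift $\sigma$ of $\Omega_0$ to $\Omega_{0,1}$ by $y\mapsto y^q$.

The module $M_1=M\otimes\K_1\weak{x}$, with the operator $\partial_x$, is an isocrystal on $\A^1/\K_1$. It is potentially Frobenius: use $\Omega_0'=(\widehat\Omega_{0,1})^{\mathrm{ac}}$ and $\Omega'=\Omega\otimes_{\Omega_0}\Omega_0'$. The latter is a field, because $\Omega/\Omega_0$ is totally ramified and $\Omega'_0$ has the same value group as $\Omega_0$.

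Let $N^0$ and $N^1$ be the kernel and cokernel of $\partial_x$ on $M_1$. By Proposition \ref{line} they are finite dimensional over $\K_1$, and their formation commutes with extension of scalars. The operators $\partial_{y_j}$ give them integrable connections. So they come from free $A_S$-modules $N^i_S$ with integrable connection, for $S$ small.

We claim that $N^i_S$ is a potentially Frobenius isocrystal once $S$ is small enough. Let $M_{0,1}$ and $N_0^i$ be the corresponding objects over $\Omega_{0,1}$, built from the $F$-isocrystal of Definition \ref{potF}. Proposition \ref{line} gives horizontal isomorphisms
$$N^i\otimes\Omega_1\cong N^i_0\otimes\Omega_1,\qquad\sigma^*N_0^i\cong H^i(\DR(\sigma^*M_{0,1})),$$
where the de Rham complex is taken in the variable $x$. Pullback along $x\mapsto x^q$ embeds this complex as a direct summand, namely the part of degree zero for the $\Z/q$-grading in which $x$ and $dx$ have degree one. Composing with the Frobenius structure gives a horizontal injection $\sigma^*N_0^i\to N_0^i$, which is bijective by dimension.

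All of these data are defined over some $S$. By (b), $N_0^i$ is then an overconvergent $F$-isocrystal on $S_{\bar\kappa}/\Omega_0$. Since $A_S\to(A_S)_\Omega$ is isometric, $N_S^i$ satisfies (\ref{conv}). This proves the claim.

\medskip\noindent\emph{Step 4: the induction step.}
By Proposition \ref{derham}, $\colim_S\RG_\rig(S\times\A^1/\K,E)$ is the de Rham complex of $M_1$ in all $d$ variables. It lies in a triangle with outer terms
$$\colim_S\DR(N_S^0)\qquad\text{and}\qquad\colim_S\DR(N_S^1)[-1].$$
By Proposition \ref{line} for $\K_1\to\Lambda$, there is a compatible triangle over $\cL$ formed from the $(N_S^i)_\cL$. The induction hypothesis applies to each $(S,N_S^i)$, and gives $\colim_SQ(S\times\A^1)=0$. By Step 1 this colimit is $Q(\A^d)$. This completes the smooth case.

\medskip\noindent\emph{Step 5: arbitrary varieties.}
Fix $n$. Choose a hypercover of $X_{\bar\kappa}$ as in (d), descend its $(n+1)$-truncation to a finite extension of $\kappa$, and take the coskeleton. We may thus assume that $X$ has a proper hypercover $X_\bullet$ with $X_j$ smooth for $j\leq n+1$. Proposition \ref{descent} gives a spectral sequence
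$$H^i(Q(X_j))\Rightarrow H^{i+j}(Q(X)),$$
whose terms vanish unless $i\geq-1$ and $j\geq n+2$. Hence $H^i(Q(X))=0$ for $i\leq n$. As $n$ was arbitrary, $Q(X)=0$.

Finally, base change to $\Omega$, both from $\K$ and from $\Omega_0$, reduces finite dimensionality to (c).
\end{proof}

\begin{cor}\label{frobbij}
If $\sigma$ is a Frobenius lift on $\K$ and $E$ is an $F$-isocrystal on $X/\K$, then the linearised Frobenius
$$H^i_\rig(X/\K,E)\otimes_{\K,\sigma}\K\to H^i_\rig(X/\K,E)$$
is an isomorphism.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the extension $\sigma$, and Proposition \ref{descent} to the relative Frobenius of $X$.
\end{proof}

Combining these results with Theorem \ref{compare} and Example \ref{examples}(2), we obtain the theory for valued fields.

\begin{cor}\label{valued}
Let $\kappa_0$ be any valued field of characteristic $p$, with perfection $\kappa$. Let $X$ be a $\kappa_0$-variety and $E$ an $F$-isocrystal on $X_\kappa/\cE^\dagger(\kappa)$, for instance the constant one. Then $H^i_\rig(X_\kappa/\cE^\dagger(\kappa),E)$ is a finite dimensional $\varphi$-module over $\cE^\dagger(\kappa)$. Its scalar extension to $W(\kappa)[1/p]$ is Berthelot's rigid cohomology of $\hat E$, and its formation commutes with every extension of valued fields.\qed
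\end{cor}

If the valuation ring of $\kappa_0$ has a flat complete lift $R$, one may use $\cE_R^\dagger$ in Theorem \ref{main} and avoid the perfection.

\section{Failure of base change without Frobenius}

In this last section we return to $\ekd$, and put $R=\V\pow{t}$. The example is a $\mathbb G_m$-bundle over an elliptic curve. Its cohomology splits into weights $n\in\Z$, each governed by a line bundle of degree zero. These line bundles are non-trivial over $k\lser{t}$, but become trivial at points $t_j$ with $|t_j|\to1$. A Liouville exponent makes the resulting classes survive in de Rham cohomology.

Define $n_1=1$ and $n_{j+1}=n_j+p^{n_j+j}$, and let $a=-\lim_jn_j\in\Z_p$. Then
\begin{equation}\label{liou}
n_j+a=p^j\epsilon_j,\qquad|\epsilon_j|=p^{-n_j}.
\end{equation}
We have $a\notin\Z$, since otherwise $n_j+a$ would be a non-zero integer divisible by $p^{n_j}$ for every $j$.

Let $J$ be an elliptic curve over $\V$. Line bundles with connection on $J$ are classified by the universal vector extension $J^\natural$, a smooth extension of $J$ by the additive group of invariant differentials \cite{MM}. The points of the formal group of $J^\natural$, with values in the maximal ideal of a complete local $\V$-algebra, form a $\Z_p$-module, functorially in the algebra. Choose such a point $\cP$ over $R$ which lifts the point with parameter $t$ of the formal group of $J$. We get line bundles with connection $\cP^b$ on $J_R/R$ for all $b\in\Z_p$.

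Let $f:G\to J_R$ be the relative spectrum of $\bigoplus_{n\in\Z}\cP^n$, and put $X=G\otimes_Rk\lser{t}$. If $x$ is a local generator of $\cP$ with $\nabla x=\omega x$, the forms $dx/x-\omega$ glue to a closed form $\vartheta$ on $G$. A section $s$ of $\cP^n$, viewed as a function on $G$, satisfies $ds=\nabla s+ns\vartheta$. For $b\in\Z_p$ put
$$E_b=(f^*\cP^b,\nabla+b\vartheta).$$
Then $E_b\otimes E_{b'}\cong E_{b+b'}$. Also $E_1$ is trivial, because the tautological generator of $f^*\cP$ is horizontal. We use the smooth and proper frame for $X$ given by the $\pi$-adic completion of the $\mathbb P^1$-bundle compactifying $G$.

\begin{lem}
The connection $E_a$ is overconvergent, and so defines an object of $\Isoc(X/\ekd)$.
\end{lem}

\begin{proof}
Overconvergence is local on $X$ \cite[Corollary 5.14]{LP1}, so by Remark \ref{liftrem} it suffices to check (\ref{conv}) in local \'etale coordinates. For each $N$ we can write $a\in\Z+p^Nb$ with $b\in\Z_p$, and then $E_a\cong E_b^{\otimes p^N}$.

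Shrinking to a dense open set does not change the norm. So we may assume that $E_b$ has an integral generator $e$, whose connection form is closed and integral. Integrating this form shows that the Taylor series of $e$ is $\exp(\sum_{I\neq0}d_Iz^I)e$, with $|d_I|\leq|I|$. That of $e^{\otimes p^N}$ is $\exp(p^N\sum d_Iz^I)e^{\otimes p^N}$. It converges at a given radius $\eta<1$ as soon as $p^{-N}\sup_mm\eta^m<p^{-1/(p-1)}$, which holds for large $N$.
\end{proof}

\begin{theo}\label{counter}
We have $H^i_\rig(X/\ek,\hat E_a)=0$ for all $i$, while $H^3_\rig(X/\ekd,E_a)$ is infinite dimensional over $\ekd$.
\end{theo}

\begin{proof}
The direct image under $f$ of the de Rham complex of $E_a$ is the direct sum, over $n\in\Z$, of the total complexes of
$$\cP^{n+a}\otimes\Omega^\bullet_{J_R/R}\xrightarrow{\ n+a\ }\cP^{n+a}\otimes\Omega^\bullet_{J_R/R}\cdot\vartheta.$$
Cover $J$ by two affine open sets. Let $(L_n^\bullet,\delta)$ be the $p$-adically completed alternating \v{C}ech complex of the $n$th summand. It lies in degrees $0$ to $3$.

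The sets $|t|\geq\rho^{-1}$, $\rho^{-1}\leq|x|\leq\rho$ are cofinal among the neighbourhoods of the tube of $X$, and their parts over the two open sets are affinoid. The tube of the compactification is quasi-compact, so cohomology commutes with the colimit over $\rho$. Hence $H^*_\rig(X/\ekd,E_a)$ is computed by the complex of families $(c_n)_{n\in\Z}$ such that, for some $\rho>1$,
$$c_n\in L_n^\bullet\widehat\otimes_R\cE_{t,\rho}\qquad\text{and}\qquad\|c_n\|_{t,\rho}\,\rho^{|n|}\to0.$$
Similarly $H^*_\rig(X/\ek,\hat E_a)$ is computed by the families with $c_n\in L_n^\bullet\widehat\otimes_R\ek$ and $|c_n|\rho^{|n|}\to0$ for some $\rho>1$.

The formal group of $J$ has finite height and $n+a\neq0$, so $[n+a](t)$ is non-zero modulo $\pi$. Thus $\cP^{n+a}$ is a non-trivial line bundle of degree zero on $J_{k\lser{t}}$, and has no cohomology. Its completed \v{C}ech differential over $\ek$ is therefore an isometric isomorphism, for every $n$. Since $\Omega^1_J$ is trivial, filtering by the degree of forms shows that the complex over $\ek$ is acyclic. This proves the first assertion.

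Now let $t_j$ be the parameter of a point of exact order $p^j$ in the formal group of $J$, and put $\V_j=\V[t_j]$. We have $|t_j|\to1$, because the formal logarithm has finitely many zeros in each closed disc of radius less than $1$. At $t=t_j$ the connection $\cP^{p^j}$ has the form $(\cO,d+\omega_j)$, with $\omega_j$ an invariant differential over $\V_j$. By (\ref{liou}),
$$\cP^{n_j+a}|_{t=t_j}\cong(\cO,d+\epsilon_j\omega_j).$$
The module $L^3_{n_j}$ consists of \v{C}ech $1$-cochains of $\cP^{n_j+a}\otimes\Omega^1$. Specialising at $t_j$ and taking the cohomology class gives an $R$-linear surjection
$$\ell_j:L^3_{n_j}\to H^1(J_{\V_j},\Omega^1)\cong\V_j.$$
It kills \v{C}ech coboundaries. It also kills the image of $d$, since $d:H^1(\cO)\to H^1(\Omega^1)$ is zero. The remaining terms of $\delta$ are multiplication by $\epsilon_j\omega_j$ and by $n_j+a$. So $\ell_j(\delta L^2_{n_j})\subset\epsilon_j\V_j$. If $|t_j|\geq\rho^{-1}$, then evaluation at $t_j$ has norm at most $1$ on $\cE_{t,\rho}$. In that case $\ell_j$ extends by scalars, and
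\begin{equation}\label{est}
|\ell_j(\delta c)|\leq p^{-n_j}\|c\|_{t,\rho}\qquad(c\in L^2_{n_j}\widehat\otimes_R\cE_{t,\rho}).
\end{equation}

Choose $\gamma_j\in L^3_{n_j}$ with $\ell_j(\gamma_j)=1$. For an infinite set $\Sigma$ of positive integers, let $\xi_\Sigma$ be the family whose component in weight $n_j$ is $p^{n_j}\gamma_j$ for $j\in\Sigma$, and whose other components vanish. It satisfies the growth condition for any $\rho<p$. It is a cocycle because it has top degree.

Let $\Sigma_1,\Sigma_2,\ldots$ be pairwise disjoint infinite sets, and suppose that the classes of the $\xi_{\Sigma_i}$ are linearly dependent. After scaling and renumbering, some finite sum $\xi_{\Sigma_1}+\sum_{i>1}\lambda_i\xi_{\Sigma_i}$ is the coboundary of a family $(c_n)$, defined for some $\rho>1$. For $j\in\Sigma_1$ we then have $\delta c_{n_j}=p^{n_j}\gamma_j$. For all large $j\in\Sigma_1$, the estimate (\ref{est}) gives $\|c_{n_j}\|_{t,\rho}\geq1$. This contradicts the growth condition on $(c_n)$, so the classes are linearly independent.
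\end{proof}

\end{document}
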